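\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\crn}{\mathfrak{cr}_n}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
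\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Vector fields tangent to the Cremona group]{Vector fields tangent to the Cremona group\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mumford asked for the Lie algebra of rational vector fields that integrate to families of Cremona transformations. We describe it in every dimension $n\ge2$. A vector field is the leading term of such a family exactly when each of its polar hypersurfaces is a component of a limit of hypersurfaces contracted by Cremona transformations. These fields form the simple Lie algebra of derivations of a principal ideal domain whose automorphism group is the Cremona group. The polar hypersurfaces are uniruled and their adjoint divisors are not pseudoeffective. For $n\ge4$ the passage to limits cannot be omitted. For example, every smooth cubic threefold in $\PP^4$ is a pole, although no Cremona transformation contracts it.
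\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background and notation}
The Cremona group $\Cr_n=\Aut_\C\C(x_1,\dots,x_n)$ carries a natural notion of algebraic family, due to Demazure \cite{De70}. Over the dual numbers, every rational vector field defines a deformation of the identity. Most of these do not come from actual families. In 1974 Mumford \cite{Mu76} posed the problem of topologizing $\Cr_2$ and attaching to it a Lie algebra ``consisting, roughly, of those meromorphic vector fields $D$ on $\PP^2(\C)$ which `integrate' into an analytic family of Cremona transformations''. Blanc and Furter \cite{BF13} settled the topological part for all $n$. They constructed a Euclidean group topology on $\Cr_n$ and proved that $\Cr_n$ is not an ind-group for $n\ge2$ (see also \cite{Bl17}). We treat the infinitesimal part in the same generality.

Birational flows of the plane were studied by Cerveau and D\'eserti \cite{CD13}, and degenerations of plane Cremona transformations in \cite{BCM15,BC16}. A family need not be a flow, and its members can have much larger degree than its limit. Our main concern is dimension at least three, where the transformations preserving conic bundles make $\Cr_n$ very different from $\Cr_2$ \cite{BLZ21}. We find a trace of these transformations in the Lie algebra.

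Throughout, $n\ge2$, $x=(x_1,\dots,x_n)$ are affine coordinates on $\A^n\subset\PP^n$, and $\dd_i=\dd/\dd x_i$. Hypersurfaces are irreducible. A rational vector field is a derivation $D=\sum f_i\dd_i$ of $\C(x)$, and its \emph{polar hypersurfaces} are those along which it is not regular.

\subsection{Main theorems}

\begin{theorem}\label[theorem]{thm:main1}
A nonzero rational vector field on $\PP^n$ is the leading term of an arc in $\Cr_n$ \textup{(}\cref{def:arc}\textup{)} if and only if all its polar hypersurfaces are weakly contractible \textup{(}\cref{def:weak}\textup{)}.
\end{theorem}

Let $\crn$ consist of $0$ and the leading terms of all arcs. Let $A_n\subset\C(x)$ be the ring obtained from $\C[x]$ by inverting the equations of all weakly contractible hypersurfaces.

\begin{theorem}\label[theorem]{thm:main2}
The ring $A_n$ is a principal ideal domain, and
\[
\Cr_n=\Aut_\C(A_n),\qquad\crn=\Der_\C(A_n).
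\]
The Lie algebra $\crn$ is simple.
\end{theorem}

The group $\Cr_n$ itself is not simple \cite{CL13,BLZ21}.

\begin{remark}\label[remark]{rem:stable}
Every cylinder $\{q(x_1,\dots,x_{n-1})=0\}$ is contracted by $x_n\mapsto qx_n$. By \cref{thm:main1}, every rational vector field in $n-1$ variables belongs to $\crn$. Thus the obstruction to integrating a given field disappears when one variable is added.
\end{remark}

\subsection{Arcs and weakly contractible hypersurfaces}
Let $R\subset\C[[t]]$ be the ring of algebraic power series and $L$ its fraction field. The Gauss valuation $v$ on $L(x)$ assigns to a polynomial the least $t$-adic order of its coefficients. Its valuation ring $\cO_v$ has residue field $\C(x)$, and a bar denotes reduction modulo $t$. A polynomial $Q$ is \emph{primitive} if $v(Q)=0$.

\begin{definition}\label[definition]{def:arc}
An \emph{arc in $\Cr_n$} is an $L$-automorphism $g$ of $L(x)$ with $g(x_i)\in x_i+t\cO_v$ for all $i$. If $g\ne\mathrm{id}$, there are a unique $m\ge1$ and a unique nonzero vector field $D=\sum f_i\dd_i$ with
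\[
g(x_i)\equiv x_i+t^mf_i\pmod{t^{m+1}}.
\]
We call $m$ the \emph{order} and $D$ the \emph{leading term} of $g$.
\end{definition}

So an arc is a family of Cremona transformations through the identity, parametrized by a germ of a smooth algebraic curve. Analytic and formal families have the same leading terms (\cref{lem:formal}). Arcs of all orders are allowed, which means that $\crn$ is the tangent cone at the identity. We do not claim that the order can always be taken to be one.

\begin{definition}\label[definition]{def:weak}
A hypersurface in $\PP^n$ over an algebraically closed field is \emph{contractible} if some Cremona transformation maps it to a subvariety of codimension at least two. A complex hypersurface $S$ is \emph{weakly contractible} if it is a component of $\{\overline Q=0\}$ for a primitive form $Q\in R[X_0,\dots,X_n]$ which defines a contractible hypersurface over the algebraic closure of $L$.
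\end{definition}

Contractible hypersurfaces are weakly contractible, by taking $Q$ constant in $t$. In the other direction we prove two necessary conditions which involve neither limits nor Cremona transformations.

\begin{theorem}\label[theorem]{thm:adjoint}
Let $S\subset\PP^n$ be a weakly contractible hypersurface of degree $d$. Let $X\to\PP^n$ be a birational morphism from a smooth projective variety on which the strict transform $\widetilde S$ is smooth. Then the following hold.
\begin{enumerate}[(1)]
\item $S$ is uniruled.
\item $K_X+\widetilde S$ is not pseudoeffective.
\end{enumerate}
In particular, $S$ has a point of multiplicity greater than $d/(n+1)$.
\end{theorem}

The adjoint divisor $K_X+\widetilde S$ is a standard tool for Cremona equivalence \cite{KM82,MP12}. Statement (2) is easy for contractible $S$. The point is that it passes to components of limits, which may be multiple and arbitrarily singular. For curves, (1) and (2) force contractibility (\cref{rem:plane}). In higher dimension this fails.

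\begin{theorem}\label[theorem]{thm:exotic}
For every $n\ge4$ there is a weakly contractible hypersurface in $\PP^n$ which is not ruled, and hence not contractible. Every smooth cubic threefold in $\PP^4$ is an example. Consequently, for $n\ge4$ the $\Cr_n$-conjugates of the polynomial vector fields generate a proper subalgebra of $\crn$.
\end{theorem}

We first show that a Lie algebra containing the polynomial vector fields is determined by its poles (\cref{prop:classification}). The poles of $\crn$ are then found by a Jacobian computation and a specialization argument (\cref{sec:poles}). \Cref{thm:adjoint} is proved with the minimal model program (\cref{sec:adjoint}), and \cref{thm:exotic} with conic bundles (\cref{sec:conic}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Leading terms}
\Cref{def:arc} makes sense over any algebraically closed field $k$ of characteristic zero. We call an arc \emph{rational} if it is defined over $k(t)$. We write $W=\bigoplus_ik[x]\dd_i$ for the Lie algebra of polynomial vector fields.

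If $g$ has order $m$ and leading term $D$, then Taylor's formula gives
\begin{equation}\label{eq:taylor}
g(f)\equiv f+t^mD(\bar f)\pmod{t^{m+1}}
\end{equation}
for $f\in R[x]$. Hence $g$ preserves $v$, and \eqref{eq:taylor} holds for all $f\in\cO_v$. In particular the arcs form a group.

\begin{lemma}\label[lemma]{lem:lie}
Together with $0$, the leading terms of arcs form a Lie algebra over $k$ which contains $W$ and is invariant under $\Cr_n(k)$. The same is true for rational arcs.
\end{lemma}

\begin{proof}
Substituting $ct^j$ for $t$ multiplies the order $m$ by $j$ and the leading term by $c^m$. So we can rescale leading terms, and we can give two arcs $g,g'$ the same order $m$. Let $D,D'$ be their leading terms. By \eqref{eq:taylor}, as operators on $\cO_v$,
\begin{align*}
gg'&\equiv1+t^m(D+D')\pmod{t^{m+1}},\\
(g'g)^{-1}gg'&\equiv1+t^{2m}[D,D']\pmod{t^{2m+1}}.
\end{align*}
Thus we have a Lie algebra. An element $\varphi\in\Cr_n(k)$ preserves $\cO_v$, and $\varphi g\varphi^{-1}$ has leading term $\varphi D\varphi^{-1}$. All these operations preserve rational arcs.

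If a polynomial $a$ does not involve $x_i$, then $x_i\mapsto x_i+ta$ and $x_i\mapsto(1+ta)x_i$ are rational arcs with leading terms $a\dd_i$ and $ax_i\dd_i$. These fields generate $W$, as in Anders\'en--Lempert theory \cite{AL92,KK08}. Indeed, for $a\in k[x_2,\dots,x_n]$ and $j\ge0$,
\[
[x_1^j\dd_2,\;ax_2\dd_1]-[x_1^jx_2\dd_2,\;a\dd_1]=x_1^ja\,\dd_1.\qedhere
\]
\end{proof}

\begin{lemma}\label[lemma]{lem:formal}
Replacing $R$ by $\C[[t]]$ or by $\C\{t\}$ in \cref{def:arc} does not change the set of leading terms.
\end{lemma}

\begin{proof}
Let $g$ be a formal arc of order $m$. Represent the corresponding birational map and its inverse by tuples of forms $G,G'$ over $\C[[t]]$, each with nonzero reduction. They satisfy $X_jG'_i(G)=X_iG'_j(G)$, which is a finite system of polynomial equations in the coefficients. By Artin approximation \cite[Theorem 1.10]{Ar69} it has solutions in $R$ congruent to $(G,G')$ modulo any given power of $t$. If this power is large, then $G'(G)$ remains nonzero, so the new tuple $G$ is birational. Since $g(x_i)=G_i/G_0$ and $G_0$ is primitive, the leading term depends only on $G$ modulo $t^{m+1}$. Finally, $R\subset\C\{t\}\subset\C[[t]]$.
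\end{proof}

Every finite extension of $L$ is obtained by adjoining a root of $t$, and is isomorphic to $L$. We make such extensions without changing notation. They do not change reductions modulo $t$.

\subsection{Contractible hypersurfaces}
We use two classical theorems. A divisor contracted by a birational map to a smooth projective variety is ruled (Abhyankar, see \cite[Theorem VI.1.2]{Ko96}). If a normal variety is projective and flat over a smooth complex curve and its generic fiber is ruled, then all components of its closed fibers are ruled (Matsusaka, see \cite[Theorem IV.1.6]{Ko96}).

\begin{lemma}\label[lemma]{lem:contractible}
A hypersurface $S\subset\PP^n_k$ other than the hyperplane at infinity is contractible if and only if it is a polar hypersurface of some $\Cr_n(k)$-conjugate of a polynomial vector field.
\end{lemma}

\begin{proof}
Let $\varphi=(\varphi_1,\dots,\varphi_n)$ contract $S$. After a projective change of coordinates in the target, the $\varphi_j$ are regular at the generic point of $S$. The determinant of $(\dd_i\varphi_j)$ vanishes along $S$, so some entry of the inverse matrix has a pole there. Thus one of the fields $\dd/\dd\varphi_j$, which are conjugate to the $\dd_j$, has a pole along $S$.

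Conversely, suppose $S$ is not contractible. Since hyperplanes are contractible, no Cremona transformation maps $S$ onto the hyperplane at infinity. So each of them is a local isomorphism into $\A^n$ at the generic point of $S$, and pulls back polynomial fields to fields regular there.
\end{proof}

\section{Lie algebras containing the polynomial vector fields}\label{sec:lie}

The next identity recovers the coefficients of a vector field from brackets. It is a second difference of the kind used by Billig and Futorny \cite{BiF16} in the representation theory of Lie algebras of vector fields.

\begin{lemma}\label[lemma]{lem:identity}
For $D=\sum f_l\dd_l\in\Der_kk(x)$, $c\in k(x)$ and all $i,j$,
\begin{multline*}
\bigl[cx_j^2\dd_j,[\dd_i,D]\bigr]-2\bigl[cx_j\dd_j,[x_j\dd_i,D]\bigr]+\bigl[c\dd_j,[x_j^2\dd_i,D]\bigr]\\
=-2(1+\delta_{ij})\,cf_j\,\dd_i.
\end{multline*}
\end{lemma}

\begin{proof}
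Put $p=x_j$, $f=f_j$ and $Y_l=[p^l\dd_i,D]$. The rule $[a\xi,Y]=a[\xi,Y]-Y(a)\xi$ gives $Y_1=pY_0-f\dd_i$ and $Y_2=p^2Y_0-2pf\dd_i$. By the same rule, the left side of the identity equals
\[
c\bigl(p^2[\dd_j,Y_0]-2p[\dd_j,Y_1]+[\dd_j,Y_2]\bigr)-\bigl(Y_0(cp^2)-2Y_1(cp)+Y_2(c)\bigr)\dd_j.
\]
After inserting the formulas for $Y_1$ and $Y_2$, the first parenthesis becomes $-2f\dd_i$ and the second becomes $2\delta_{ij}cf$.
\end{proof}

\begin{proposition}\label[proposition]{prop:classification}
Let $\fg$ be a Lie algebra with $W\subset\fg\subset\Der_kk(x)$. Let $A$ be obtained from $k[x]$ by inverting every irreducible polynomial along which some element of $\fg$ has a pole. Then $\fg=\bigoplus_iA\dd_i=\Der_k(A)$.
\end{proposition}

\begin{proof}
Put $B=\{c\in k(x):cW\subset\fg\}$, a $k[x]$-module containing $k[x]$. Let $D=\sum f_l\dd_l\in\fg$ and $c\in B$. By \cref{lem:identity}, $cf_j\dd_i\in\fg$ for all $i,j$. Letting $c$ run through $k[x]$ shows that $f_j\in B$, so $\fg=\bigoplus_iB\dd_i$. Letting $c$ run through $B$ shows that $B$ is a ring. It is stable under each $\dd_i$, because $[\dd_i,f\dd_1]=(\dd_if)\dd_1$.

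Clearly $B\subset A$. For the reverse inclusion, let $f=P/Q\in B$ with $P,Q$ coprime, and let $q$ be an irreducible factor of $Q$. We must show that $q$ is a unit of $B$. Otherwise $q$ lies in a maximal ideal $\mathfrak m$. Let $E=B/\mathfrak m$ and let $a\in E^n$ be the image of $x$. We use the Taylor homomorphism of differential algebra,
\[
B\longrightarrow E[[z_1,\dots,z_n]],\qquad b\longmapsto\sum_\alpha\frac{\dd^\alpha b\bmod\mathfrak m}{\alpha!}\,z^\alpha.
\]
It sends a polynomial $F$ to $F(a+z)$. Applied to $P=Qf$, it shows that $Q$ divides $P$ in the completed local ring of $\A^n_E$ at $a$. By faithful flatness, $Q$ divides $P$ in the local ring itself. This is impossible, since $P,Q$ remain coprime over $E$ and $Q(a)=0$.
\end{proof}

\section{The poles of leading terms}\label{sec:poles}

\begin{proposition}\label[proposition]{prop:necessary}
Every polar hypersurface of the leading term of an arc is weakly contractible.
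\end{proposition}

\begin{proof}
Let $S$ be a polar hypersurface of the leading term of $g$. We may assume that it is not the hyperplane at infinity. Write $g(x_i)=G_i/G_0$, where $x_i=X_i/X_0$ and $G_0,\dots,G_n\in R[X_0,\dots,X_n]$ are forms of degree $e$ with no common factor over $L$, not all divisible by $t$. Since $g$ reduces to the identity,
\[
\overline G_i=hX_i\qquad(0\le i\le n)
\]
for a nonzero form $h$ of degree $e-1$. The Taylor coefficients of $G_i/G_0$ with respect to $t$ are regular on $\{hX_0\ne0\}$. Hence $S\subset\{h=0\}$.

Let $J=\det(\dd G_i/\dd X_j)$. By Euler's formula,
\[
\overline J=\det\Bigl(h\delta_{ij}+X_i\frac{\dd h}{\dd X_j}\Bigr)=h^n\Bigl(h+\sum_jX_j\frac{\dd h}{\dd X_j}\Bigr)=e\,h^{n+1}.
\]
After a finite extension of $L$, the form $J$ is a product of primitive, geometrically irreducible forms. The reduction of one of them, say $Q$, vanishes on $S$. A Cremona transformation is a local isomorphism at the generic point of any hypersurface it does not contract, and its Jacobian does not vanish there. Therefore $(G_0:\dots:G_n)$ contracts $\{Q=0\}$.
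\end{proof}

For the converse it is not enough to specialize an arbitrary field with a pole along $\{Q=0\}$, since its numerator may cancel the pole in the limit. \Cref{prop:classification} supplies a field with numerator $1$.

\begin{proposition}\label[proposition]{prop:sufficient}
Every weakly contractible hypersurface other than the hyperplane at infinity is a polar hypersurface of some element of $\crn$.
\end{proposition}

\begin{proof}
Let $Q$ be as in \cref{def:weak}, and regard it as a polynomial in $x$. Let $k$ be the algebraic closure of $L$. Consider the leading terms of rational arcs over $k$, with a new parameter $s$. By \cref{lem:lie,lem:contractible}, they form a Lie algebra containing $W$ and a field with a pole along $\{Q=0\}$. By \cref{prop:classification}, this algebra contains $Q^{-1}\dd_1$.

Thus there is a $k(s)$-automorphism $\psi$ of $k(s)(x)$ with
\[
\psi(x_i)=x_i+s^mF_i(s,x),\qquad F_i(0,x)=\delta_{i1}/Q,
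\]
where $F_i$ is a quotient of polynomials in $(s,x)$ whose denominator is not divisible by $s$. After a finite extension, $\psi$ is defined over $L(s)$. Substituting an element of $L$ for $s$ gives an $L$-automorphism of $L(x)$, with finitely many exceptions. Moreover,
\[
v\bigl(F_i(t^N,x)-F_i(0,x)\bigr)\longrightarrow\infty\qquad(N\to\infty),
\]
and $Q$ is a unit of $\cO_v$. So for large $N$ the substitution $s=t^N$ produces an arc over $\C$ with leading term $\overline Q^{-1}\dd_1$. This field has a pole along every affine component of $\{\overline Q=0\}$.
\end{proof}

\section{Adjoint divisors under degeneration}\label{sec:adjoint}

We adapt the method by which Hacon, M\textsuperscript{c}Kernan and Xu prove deformation invariance of log plurigenera \cite{HMX13}. One lowers the boundary coefficient until the boundary leaves the diminished base locus, and then follows the special fiber through a minimal model program. Our family is not log smooth, so we keep track only of the generic point of $S$.

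For a pseudoeffective $\R$-divisor $M$ and a prime divisor $\Gamma$ on a smooth projective variety, let $\sigma_\Gamma(M)$ be Nakayama's asymptotic multiplicity. We need the following facts.
\begin{enumerate}[(a)]
\item If $0\le c\le\sigma_\Gamma(M)$, then $M-c\Gamma$ is pseudoeffective and $\sigma_\Gamma(M-c\Gamma)=\sigma_\Gamma(M)-c$ \cite[Lemma III.1.8]{Na04}.
\item If $\sigma_\Gamma(M)=0$, $H$ is ample and $\epsilon>0$, then $M+\epsilon H$ is $\R$-linearly equivalent to an effective divisor whose support does not contain $\Gamma$ \cite[Theorem V.1.3]{Na04}, \cite[Proposition 2.8]{ELMNP06}.
\end{enumerate}
We also use that a smooth variety with a smooth boundary divisor of coefficient at most one is a canonical pair.

\begin{lemma}\label[lemma]{lem:theta}
Let $S$, $X$ and $\widetilde S$ be as in \cref{thm:adjoint}. Suppose that $S$ is uniruled and $K_X+\widetilde S$ is pseudoeffective. Then there is $\theta\in(0,1)$ with the following property.

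Let $Y$ be a normal projective birational model of $X$ on which $\widetilde S$ appears as a divisor $S_Y$. Let $\Theta\ge0$ be a divisor not containing $S_Y$ such that $M=K_Y+\theta S_Y+\Theta$ is $\R$-Cartier, and let $f\colon Y\to Z$ be a projective morphism such that $-M$ is $f$-ample. Then no curve contracted by $f$ passes through a general point of $S_Y$.
\end{lemma}

\begin{proof}
Put $\sigma=\sigma_{\widetilde S}(K_X+\widetilde S)$. If $\sigma\ge1$, then $K_X$ is pseudoeffective by (a), although $X$ is rational. If $\sigma=0$, then $K_{\widetilde S}=(K_X+\widetilde S)|_{\widetilde S}$ is pseudoeffective by (b), although $S$ is uniruled. So $\theta=1-\sigma$ lies in $(0,1)$. Fix an ample divisor $H$ on $X$. By (a) and (b), for every $\epsilon>0$ the divisor $K_X+\theta\widetilde S+\epsilon H$ is $\R$-linearly equivalent to an effective divisor not containing $\widetilde S$.

Take a common resolution $q\colon V\to X$, $p\colon V\to Y$, and let $S_V$ be the strict transform of $\widetilde S$. As $(X,\theta\widetilde S)$ is canonical, $K_V+\theta S_V-q^*(K_X+\theta\widetilde S)$ is effective and $q$-exceptional. Pulling back by $q$ and pushing forward by $p$, we see that $K_Y+\theta S_Y+\epsilon p_*q^*H$ is $\R$-linearly equivalent to an effective divisor not containing $S_Y$.

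Choose an ample Cartier divisor $H'$ on $Y$ such that $H'-p_*q^*H$ is linearly equivalent to an effective divisor not containing $S_Y$. Then $M+\epsilon H'\sim_\R E_\epsilon\ge0$ with $S_Y\not\subset E_\epsilon$. For small $\epsilon$, the divisor $-E_\epsilon$ is $f$-ample, so its support contains every curve contracted by $f$.
\end{proof}

\begin{proposition}\label[proposition]{prop:adjoint}
If $S$ is weakly contractible, then $S$ is uniruled and $K_X+\widetilde S$ is not pseudoeffective.
\end{proposition}

\begin{proof}
The form $Q$ of \cref{def:weak} has algebraic coefficients. It therefore defines a prime divisor $\cS\subset\cX=\PP^n\times T$ over a smooth affine curve $T$, whose geometric generic fiber is contractible and whose fiber over a point $0\in T$ contains $S$. By Abhyankar's theorem, the generic fiber of $\cS$ is ruled after a finite base change. Matsusaka's theorem, applied to the normalization of $\cS$, shows that $S$ has a ruled finite cover. Hence $S$ is uniruled.

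Suppose that $K_X+\widetilde S$ is pseudoeffective, and take $\theta$ from \cref{lem:theta}. Let $m$ be the multiplicity of $S$ in the fiber $\cS_0$, put $c=\theta/m$, and let $\xi\in\cX$ be the generic point of $S$. Since $c\cS|_{\cX_0}$ has coefficient $\theta<1$ along $S$, the pair $(\cX,\cX_0+c\cS)$ is plt at $\xi$ by inversion of adjunction \cite[Theorem 5.50]{KM98}.

\emph{Step 1: a boundary.} Let $\pi\colon\cY\to\cX$ be a projective log resolution of $(\cX,\cX_0+\cS)$. Let $Y$ and $\cS'$ be the strict transforms of $\cX_0$ and $\cS$, and let $F_j$ be the other components of the fiber $\cY_0$. For small $\delta>0$ put
\[
\Delta=Y+c\cS'+(1-\delta)\sum_jF_j.
\]
The pair $(\cY,\Delta)$ is plt. Subtracting a small multiple of $\cY_0$ from $\Delta$ gives a klt pair and does not change the numerical class over $T$. So the results of \cite{BCHM10} apply to $K_\cY+\Delta$ over $T$ and over $\cX$.

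On the geometric generic fiber, $K_\cY+\Delta$ restricts to the adjoint divisor of a canonical pair with boundary $c\cS'$. If it were pseudoeffective, so would be the corresponding adjoint divisor on any higher resolution. Pushing the latter forward to a copy of $\PP^n$ on which $\cS'$ is contracted would make $K_{\PP^n}$ pseudoeffective. Hence $K_\cY+\Delta$ is not pseudoeffective over $T$.

\emph{Step 2: restoring the point $\xi$.} Every $\pi$-exceptional divisor whose center contains $\xi$ has center $S$, because $S$ has codimension two in $\cX$. Since $(\cX,\cX_0+c\cS)$ is plt at $\xi$ and $\delta$ is small, all these divisors have positive coefficient in
\[
K_\cY+\Delta-\pi^*(K_\cX+\cX_0+c\cS).
\]
Run a $(K_\cY+\Delta)$-minimal model program with scaling over $\cX$. It terminates \cite[Corollary 1.4.2]{BCHM10}, and by the negativity lemma it contracts all these divisors. As $\cX$ is smooth, the resulting model is isomorphic to $\cX$ near $\xi$. Denote the resulting pair again by $(\cY,\Delta)$. It is $\mathbb Q$-factorial and plt, and $K_\cY+\Delta$ is still not pseudoeffective over $T$.

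\emph{Step 3: the program over $T$.} By \cite[Corollary 1.3.3]{BCHM10}, a $(K_\cY+\Delta)$-minimal model program over $T$ ends with a Mori fiber space. We claim that each of its extremal contractions is an isomorphism near $\xi$. This is absurd for the last one.

Suppose that the claim holds up to a pair $(\cY_i,\Delta_i)$, and let $f$ be the next contraction. The transform $Y_i$ of $Y$ has not been contracted, and it is normal because the pair is plt. Near $\xi$ we may identify $(\cY_i,\Delta_i)$ with $(\cX,\cX_0+c\cS)$. Adjunction therefore gives
\[
(K_{\cY_i}+\Delta_i)|_{Y_i}=K_{Y_i}+\theta S_i+\Theta,
\]
where $S_i$ is the closure of $\xi$ and $\Theta\ge0$ does not contain $S_i$.

If $f$ is not an isomorphism near $\xi$, then through a general point of $S_i$ there passes an irreducible curve contracted by $f$. It lies in the fiber over $0$. Since $Y_i$ is the only component of this fiber through that point, the curve lies in $Y_i$. This contradicts \cref{lem:theta} for $f|_{Y_i}$, and the claim follows.
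\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of \cref{thm:main1}]
By \cref{lem:lie}, $\crn$ is a Lie algebra containing $W$. By \cref{prop:necessary,prop:sufficient}, the affine polar hypersurfaces of its elements are exactly the affine weakly contractible hypersurfaces. \Cref{prop:classification} gives
\begin{equation}\label{eq:main}
\crn=\bigoplus_iA_n\dd_i=\Der_\C(A_n).
\end{equation}
The hyperplane at infinity is contractible, so it imposes no condition.
\end{proof}

\begin{proof}[Proof of \cref{thm:main2}]
A prime ideal of $\C[x]$ of height at least two contains a nonzero polynomial in $x_1,\dots,x_{n-1}$. Such a polynomial is a unit of $A_n$ by \cref{rem:stable}. Hence $A_n$ is a factorial ring of dimension at most one, and so a principal ideal domain.

By \eqref{eq:main}, $A_n=\{f\in\C(x):f\cdot\crn\subset\crn\}$. Since $\Cr_n$ preserves $\crn$, it preserves $A_n$. Conversely, an automorphism of $A_n$ extends uniquely to its fraction field $\C(x)$.

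Simplicity is an instance of Jordan's theorem \cite{Jo86}, and also follows from \cref{lem:identity}. Indeed, let $\mathfrak I$ be a nonzero ideal of $\crn$, and let $f\ne0$ be a coefficient of one of its elements. The lemma shows that $A_nf\dd_i\subset\mathfrak I$ for all $i$. Thus $\mathfrak I$ contains $P\dd_1$ for a nonzero polynomial $P$. Brackets with the $\dd_j$ give $\dd_1\in\mathfrak I$, and the lemma then gives $\mathfrak I=\crn$.
\end{proof}

\begin{proof}[Proof of \cref{thm:adjoint}]
Statements (1) and (2) are \cref{prop:adjoint}. Suppose that all points of $S$ have multiplicity at most $\mu=d/(n+1)$. Then $\mu\ge1$, and the divisor $S/\mu$ has multiplicity at most one everywhere. This implies that $(\PP^n,S/\mu)$ is canonical. Since $K_{\PP^n}+S/\mu\sim_{\mathbb Q}0$, the divisor $K_X+\widetilde S/\mu$ is $\mathbb Q$-linearly equivalent to an effective divisor. This contradicts (2).
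\end{proof}

\begin{example}
A general projection to $\PP^3$ of a smooth surface has points of multiplicity at most three. If its degree is at least $12$, then it is not a polar hypersurface of any element of $\mathfrak{cr}_3$. This applies to rational surfaces, so condition (1) of \cref{thm:adjoint} alone is not sufficient.
\end{example}

\begin{remark}\label[remark]{rem:plane}
For $n=2$, a weakly contractible curve $S$ is rational and satisfies $|2K_X+\widetilde S|=\emptyset$, by \cref{thm:adjoint}. By the criterion of Coolidge and Kumar--Murthy \cite[2.4, 2.6]{KM82}, these two conditions imply that $S$ is Cremona equivalent to a line (see also \cite[\S2]{Pa14}). So the two notions of \cref{def:weak} agree in the plane.
\end{remark}

\section{Conic bundles and non-contractible poles}\label{sec:conic}

\begin{proposition}\label[proposition]{prop:conic}
Let $\C\subset F\subset\C(x)$ be a subfield such that $\C(x)$ is the function field of a smooth conic over $F$. Then every hypersurface $S$ for which $\ord_S$ is nontrivial on $F$ is weakly contractible.
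\end{proposition}

\begin{proof}
We may assume that $S$ is not the hyperplane at infinity. Let $q$ be a ternary quadratic form over $F$ defining the conic. Choose a nonzero $N\in\mathfrak{so}(q)$, and let $D\ne0$ be the vector field that it induces on the conic. For $r\in F^*$, the Cayley transform
\[
(1+trN)(1-trN)^{-1}\in\mathrm{SO}(q)\bigl(F(t)\bigr)
\]
acts on the conic over $F(t)$ and reduces to the identity at $t=0$. It defines a rational arc of order one with leading term $2rD$. If $\ord_S(r)$ is sufficiently negative, this field has a pole along $S$. Now apply \cref{prop:necessary}.
\end{proof}

\begin{proof}[Proof of \cref{thm:exotic}]
\emph{Cubic threefolds.} Let $S=\{P=0\}\subset\PP^4$ be a smooth cubic. Choose a line $\ell\subset S$ and a general cubic form $P'$ vanishing on $\ell$. The planes through $\ell$ are parametrized by $\PP^2$. On the generic one, $P$ and $P'$ cut out $\ell$ and two residual conics, the second of which is smooth. The generic member of the pencil spanned by these conics is therefore smooth. So \cref{prop:conic} applies to $F=\C(\PP^2)(P/P')$, and $S$ is weakly contractible.

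If $S$ were birational to $Z\times\PP^1$, then the surface $Z$ would be unirational, hence rational. Then $S$ would be rational, contrary to the theorem of Clemens and Griffiths \cite{CG72}.

\emph{Arbitrary $n\ge4$.} Put $u=x_1^2-x_3x_2^2$ and $F=\C(u,x_3,\dots,x_n)$. Then $\C(x)$ is the function field of a smooth conic over $F$. Let
\[
B=\{u^n+x_3^n+\dots+x_n^n=1\}\subset\A^{n-1},
\]
and let $S$ be its preimage under $(u,x_3,\dots,x_n)\colon\A^n\to\A^{n-1}$. All fibers of this map are curves, and its generic fiber over $B$ is geometrically irreducible. Hence $S$ is irreducible. It is weakly contractible by \cref{prop:conic}.

The conic $x_1^2-x_3x_2^2=uz^2$ has no point over $\C(B)$. Indeed, $x_3$ is a uniformizer along the divisor $B\cap\{x_3=0\}$. This divisor has positive dimension, and $u$ is not a square in its function field, since $u$ has a simple zero there. Take a solution in the local ring of this divisor, not all of whose coordinates are divisible by $x_3$. Reduction shows that $x_1$ and $z$ are divisible by $x_3$, and then so is $x_2$, a contradiction.

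Suppose that $S$ is birational to $Z\times\PP^1$. The projective closure of $B$ is smooth with trivial canonical bundle, so $B$ is not uniruled. Hence $S\to B$ factors rationally through $Z$. The extension $\C(Z)/\C(B)$ is finite, and $\C(B)$ is algebraically closed in $\C(S)$. Thus $\C(Z)=\C(B)$, and the conic is rational over $\C(B)$, a contradiction.

In both cases $S$ is not ruled, so it is not contractible by Abhyankar's theorem. By \cref{lem:contractible}, all conjugates of polynomial vector fields are regular along $S$, and so are their brackets. By \cref{thm:main1}, some element of $\crn$ has a pole along $S$.
\end{proof}

By \cref{lem:contractible,prop:classification}, the subalgebra in \cref{thm:exotic} consists of the fields whose polar hypersurfaces are all contractible. We do not know whether it is proper for $n=3$. We also do not know whether conditions (1) and (2) of \cref{thm:adjoint} characterize weak contractibility for $n\ge3$. A first test case is a smooth quartic threefold in $\PP^4$.

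\begin{thebibliography}{ELMNP06}
\bibitem[AL92]{AL92} E. Anders\'en and L. Lempert, \emph{On the group of holomorphic automorphisms of $\C^n$}, Invent. Math. 110 (1992), 371--388.
\bibitem[Ar69]{Ar69} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.
\bibitem[BiF16]{BiF16} Y. Billig and V. Futorny, \emph{Classification of irreducible representations of Lie algebra of vector fields on a torus}, J. Reine Angew. Math. 720 (2016), 199--216.
\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.
\bibitem[BCM15]{BCM15} C. Bisi, A. Calabri and M. Mella, \emph{On plane Cremona transformations of fixed degree}, J. Geom. Anal. 25 (2015), 1108--1131.
\bibitem[Bl17]{Bl17} J. Blanc, \emph{Algebraic structures of groups of birational transformations}, in: Proc. Sympos. Pure Math. 94, Amer. Math. Soc., 2017.
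\bibitem[BC16]{BC16} J. Blanc and A. Calabri, \emph{On degenerations of plane Cremona transformations}, Math. Z. 282 (2016), 223--245.
\bibitem[BF13]{BF13} J. Blanc and J.-P. Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. 178 (2013), 1173--1198.
\bibitem[BLZ21]{BLZ21} J. Blanc, S. Lamy and S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021), 211--318.
\bibitem[CL13]{CL13} S. Cantat and S. Lamy, \emph{Normal subgroups in the Cremona group}, Acta Math. 210 (2013), 31--94.
\bibitem[CD13]{CD13} D. Cerveau and J. D\'eserti, \emph{Transformations birationnelles de petit degr\'e}, Cours Sp\'ecialis\'es 19, Soc. Math. France, 2013.
\bibitem[CG72]{CG72} C. H. Clemens and P. A. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972), 281--356.
\bibitem[De70]{De70} M. Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ecole Norm. Sup. 3 (1970), 507--588.
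\bibitem[ELMNP06]{ELMNP06} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye and M. Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier 56 (2006), 1701--1734.
\bibitem[HMX13]{HMX13} C. D. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013), 1077--1111.
\bibitem[Jo86]{Jo86} D. A. Jordan, \emph{On the ideals of a Lie algebra of derivations}, J. London Math. Soc. 33 (1986), 33--39.
\bibitem[KK08]{KK08} S. Kaliman and F. Kutzschebauch, \emph{Criteria for the density property of complex manifolds}, Invent. Math. 172 (2008), 71--87.
\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KM82]{KM82} N. Mohan Kumar and M. P. Murthy, \emph{Curves with negative self-intersection on rational surfaces}, J. Math. Kyoto Univ. 22 (1982/83), 767--777.
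\bibitem[MP12]{MP12} M. Mella and E. Polastri, \emph{Equivalent birational embeddings II: divisors}, Math. Z. 270 (2012), 1141--1161.
\bibitem[Mu76]{Mu76} D. Mumford, contribution to \emph{Problems of present day mathematics}, in: Mathematical developments arising from Hilbert problems, Proc. Sympos. Pure Math. 28, Amer. Math. Soc., 1976. Quoted in \cite[\S1]{BF13}.
\bibitem[Na04]{Na04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, Math. Soc. Japan, 2004.
\bibitem[Pa14]{Pa14} K. Palka, \emph{The Coolidge--Nagata conjecture, part I}, Adv. Math. 267 (2014), 1--43.
\end{thebibliography}

\end{document}
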